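\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\G}{\mathcal G}
\newcommand{\sint}{\int_X^{\pm}}
\newcommand{\negl}{O(\tau^{-\infty})}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Recovery of semi-linear equations of real principal type from Cauchy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an inverse boundary value problem for the equation $Pu+a(x,u)=0$, where $P$ is a differential operator of real principal type and of any order $m\geq 2$ on a compact manifold of dimension at least three. We prove that the Cauchy data of small solutions, together with the boundary jets of the coefficients, determine the manifold, the operator and the non-linearity up to the natural gauge. We assume that the operator and the non-linearity are non-degenerate, and we restrict perfect refocusing of bicharacteristics. We do not assume hyperbolicity, causality or convexity, and conjugate points are allowed. In particular, non-linear measurements determine pseudo-Riemannian metrics of every indefinite signature. The proof combines higher order linearization and Gaussian beams with a description of all the intersections of a generic pair of bicharacteristics.
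\end{abstract}

\section{Introduction}
We ask whether a semi-linear equation of arbitrary order, which need not be hyperbolic, can be recovered from the boundary values of its solutions. Let $M$ be a compact connected smooth manifold of dimension $n\geq 3$ with non-empty boundary. Let $P$ be a differential operator of order $m\geq 2$ on $M$ with smooth complex coefficients and real principal symbol $p$. An example is the operator $\square_g$ of a pseudo-Riemannian metric $g$ of any indefinite signature. The equation we study is
\begin{equation}\label{eq:main}
Pu+a(x,u)=0\quad\text{in } M.
\end{equation}
The function $a(x,z)$ is smooth on $M\times\{|z|<\rho\}$, holomorphic in $z$, and $O(z^2)$ as $z\to0$.

In general there is no natural well-posed boundary value problem for \eqref{eq:main}, so the measurements are described by sets of Cauchy data. We fix an integer $s>\max(m,n/2)$ and a collar $\p M\times[0,1)\subset M$ with normal derivative $\p_\nu$, and set
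\[
\mathcal C(\delta)=\big\{(u,\p_\nu u,\dots,\p_\nu^{m-1}u)|_{\p M} : u \text{ solves \eqref{eq:main}},\ \norm{u}_{H^s(M)}\leq\delta\big\}.
\]
The inverse problem is to find $M$, $P$ and $a$ from these sets for small $\delta>0$.

For linear equations, results on the recovery of a principal symbol depend strongly on the type of the equation. Wave equations with time-independent coefficients are covered by the boundary control method \cite{BK}. For time-dependent coefficients there are results under geometric restrictions, see \cite{AFO,ORS}. A solution of the smooth anisotropic Calder\'on problem for the Laplacian was announced in \cite{OAI}.

For non-linear equations, Kurylev, Lassas and Uhlmann \cite{KLU} introduced the higher order linearization method and used it to recover the conformal class of a globally hyperbolic spacetime. Later works treat lower order terms and general non-linearities \cite{CLOP,CLZ,FO,LUW}, disjoint sources and receivers \cite{FLO}, boundary measurements \cite{HUZ} and stability \cite{LLPT}. They use measurements on smaller sets than we do. However, they concern second order hyperbolic equations, and they use the causal order to deal with light rays that meet more than once.

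The work closest to ours is that of Oksanen, Salo, Stefanov and Uhlmann \cite{OSSU}, who started the study of inverse problems for general operators of real principal type. They showed that linear Cauchy data determine the scattering relation of $p$ and ray transforms of the lower order terms, and they left open the recovery of smooth coefficients from these quantities. Eptaminitakis and Stefanov \cite{ES} proved that the scattering relation determines the characteristic set up to a transformation of phase space. Such a transformation need not come from a diffeomorphism of $M$.

The equation \eqref{eq:main} was also considered in \cite{OSSU}. There $M$ and $P$ are known and $a=O(z^3)$. The function $a(x,\cdot)$ is recovered if $x$ is the only intersection point of two bicharacteristics, and the intersection is transversal. To our knowledge, it has been open whether the Cauchy data of \eqref{eq:main} determine $M$ and $P$, even for second order ultrahyperbolic equations.

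\subsection{Main results}
We write $C_x=\{\xi\in T_x^*M\setminus0: p(x,\xi)=0\}$. By a \emph{bicharacteristic} we mean an integral curve of the Hamilton field $H_p$ in the union of these cones. We say that $\xi\in C_x$ \emph{refocuses at} $y\in M$ if, for every $\xi'\in C_x$ near $\xi$, the bicharacteristic in $M$ starting at $(x,\xi')$ passes over $y$ at some non-zero time. The case $y=x$ is allowed. A non-empty set $R\subset M$ is \emph{self-focusing} if, for every $x\in R$, the covectors that refocus at points of $R$ are dense in $C_x$.

We call $P$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] Every maximal bicharacteristic in $M$ is defined on a compact interval. Neither $P$ nor its transpose $P^t$ annihilates a non-zero element of $H^m_0(M)$.
\item[(A2)] For every $x\in M$ we have $\p_\xi p\neq0$ on $C_x$. Each irreducible real factor of $p(x,\cdot)$ has degree at least two and vanishes somewhere on $C_x$.
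\item[(A3)] There is no self-focusing subset of $M$.
\end{itemize}
Condition (A1) is the assumption made on $P$ in the non-linear result of \cite{OSSU}. Its first part says that $P$ is of real principal type. Condition (A2) holds for all non-degenerate indefinite quadratic forms and for all strictly hyperbolic symbols of even order. Condition (A3) allows conjugate points and even points at which all bicharacteristics refocus. For example, it holds on every compact domain of a globally hyperbolic spacetime with a non-compact Cauchy surface. See Appendix~\ref{app}.

Consider two triples $(M_j,P_j,a_j)$, $j=1,2$, with the same boundary $\p M$, and identify their collars. We say that they have \emph{the same boundary data} if
\begin{itemize}
\item $a_1-a_2$ and the coefficients of $P_1-P_2$ vanish to infinite order on $\p M$, and
\item for every small $\delta>0$ there is $\delta'>0$ with $\mathcal C_1(\delta')\subset\mathcal C_2(\delta)$ and $\mathcal C_2(\delta')\subset\mathcal C_1(\delta)$.
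\end{itemize}
As in \cite{OSSU}, the first condition separates the interior problem from boundary determination, which is studied in that paper.

\begin{theorem}[Recovery of the equation]\label{thm:main}
Let $P_1$ and $P_2$ be admissible operators of order $m\geq2$, and let $q_j\in C^\infty(M_j)$ vanish nowhere. Assume one of the following for $j=1,2$:
\begin{itemize}
\item[(i)] $a_j(x,z)=q_j(x)z^k+O(z^{k+1})$, where $k\geq3$;
\item[(ii)] $a_j(x,z)=q_j(x)z^2+O(z^4)$, and $p_j(x,\cdot)$ is irreducible over $\R$ for every $x$.
\end{itemize}
If $(M_1,P_1,a_1)$ and $(M_2,P_2,a_2)$ have the same boundary data, then there are a diffeomorphism $\Phi:M_1\to M_2$ and nowhere vanishing $\mu,\beta\in C^\infty(M_1)$ such that
\begin{equation}\label{eq:gauge}
P_1u=\mu\,\Phi^*P_2(\Phi^{-1})^*(\beta u),\qquad a_1(x,z)=\mu(x)\,a_2(\Phi(x),\beta(x)z)
\end{equation}
for all smooth $u$ and small $z$. Moreover, $\Phi=\Id$ and $\mu=\beta=1$ to infinite order on $\p M$.
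\end{theorem}

Every such transformation preserves the boundary data, so the conclusion cannot be improved. For a pure power the gauge usually reduces to an isometry.

\begin{corollary}[Metrics of any indefinite signature]\label{cor:metric}
Let $g_j$ be indefinite pseudo-Riemannian metrics on $M_j$ such that $\square_{g_j}$ satisfies (A1) and (A3). Let $k\geq2$ be an integer with $k\neq\frac{n+2}{n-2}$. If the equations $\square_{g_j}u+u^k=0$ have the same boundary data, then $g_1=\Phi^*g_2$ for a diffeomorphism $\Phi$ that fixes $\p M$.
\end{corollary}

When $P$ is known, the non-linearity may vanish on any set. For admissible operators, the next theorem removes the intersection condition of \cite{OSSU}. In particular, it covers the wave equation on a manifold containing a neighbourhood of a hemisphere, which is given there as an example where that condition fails.

\begin{theorem}[Recovery of the non-linearity]\label{thm:a}
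Let $P$ be admissible. If $(M,P,a_1)$ and $(M,P,a_2)$ have the same boundary data and $a_1-a_2=O(z^3)$, then $a_1=a_2$.
\end{theorem}

Theorem~\ref{thm:a} is false without (A3), see Example~\ref{ex}. We do not know whether (A3) is needed in Theorem~\ref{thm:main}. That theorem also leaves out non-linearities which have both a quadratic and a cubic term.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
Suppose for simplicity that $a_j=q_jz^3$. The first linearization pairs each solution of $P_1u=0$, or of $P_1^tv=0$, with a solution on $M_2$. The third linearization shows that paired solutions satisfy
\[
\int_{M_1}q_1\,v\,u_1u_2u_3\,dV=\int_{M_2}q_2\,v\,u_1u_2u_3\,dV.
\]
We fix $x\in M_1$ and let $u_1,u_2,u_3$ be Gaussian beams through $x$ with covectors $\xi,\eta,\zeta$. If $\xi$ and $\eta$ are suitably scaled to be small, then $\xi+\eta+\zeta$ is characteristic and close to $\zeta$. We let $v$ be the beam with the opposite covector. At high frequency the identity becomes a finite sum over the points of $M_1$ and $M_2$ at which all the beams meet.

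The contribution of $x$ is not zero, so other points must cancel it. These points might lie in $M_1$, and they might change with $\xi,\eta,\zeta$. We use (A3) to show that for generic $x$ there is a single point $\Phi(x)\in M_2$ that cancels $x$ for all choices of the covectors. We then extend $\Phi$ to a diffeomorphism. The equality of the contributions of $x$ and $\Phi(x)$ gives the function $\beta$. The remaining coefficients of $P$ come from lower order terms in the amplitudes of the beams.

Gaussian beams were used in non-linear inverse problems in \cite{FLO,FO,OSSU}, among other works. Limits in which interacting covectors become parallel appear in \cite{CLOP}.

\subsection{Geometric tools}
Two geometric results take the place of the causal order. Proposition~\ref{prop:generic} says that two generic bicharacteristics from a point meet again only at \emph{foci}. These are points to which a local diffeomorphism carries the original point, together with open families of bicharacteristics through nearby points. Lemma~\ref{lem:separation} says that any set of generic points contains one that can be separated from all the others. It plays the role of the triangular separation matrices of Lassas, Liimatainen, Potenciano-Machado and Tyni \cite{LLPT}, who decoupled a sum over intersection points on a known globally hyperbolic spacetime.

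Describing a point by the light rays through it is a classical idea in Lorentzian geometry, and refocusing is the known obstruction to it \cite{CR,Low}. Our proof that $\Phi$ is smooth is in the spirit of the corresponding result for maps that preserve null geodesics \cite{HKM}.

\subsection{Preliminary definitions}
Until the end of Section~\ref{sec:proof}, the operators $P_j$ are admissible and the triples $(M_j,P_j,a_j)$ have the same boundary data. We write $X=M_1\sqcup M_2$ and regard $P$, $p$ and $q$ as objects on $X$. We let $C=\bigcup_{x\in X}C_x$. By (A2), this is a fibre bundle over $X$. The \emph{velocity} of $\xi\in C_x$ is $V(\xi)=\p_\xi p(x,\xi)$, and Euler's identity gives $\xi\cdot V(\xi)=0$.

A polynomial that vanishes on a non-empty open set of simple real zeros of an irreducible real polynomial is divisible by it, see \cite[Section 4.5]{BCR}. Thus (A2) has the following consequences.
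\begin{itemize}
\item[(P1)] No non-empty open subset of $C_x$ lies in a hyperplane. Hence the direction of $V$ is not constant on such a subset. By analyticity, hyperplane sections of $C_x$ have measure zero.
\item[(P2)] A polynomial vanishing on $C_x$ is divisible by $p(x,\cdot)$. If $p(x,\cdot)$ is irreducible, it is enough that it vanishes on a non-empty open subset of $C_x$.
\end{itemize}

We attach the exterior collar $E=\p M\times(-\delta_0,0)$ to $M_j$ and obtain an open manifold $N_j$. We extend $P_1$ and $P_2$ smoothly, with real principal symbols, so that they are equal on $E$. We write $K_j^\delta=M_j\cup(\p M\times[-\delta,0])$. We also fix auxiliary Riemannian metrics that agree on both collars. They define norms of covectors, the density $dV$ and the transpose.

We take $\delta_0$ so small that $V\neq0$ on the characteristic set over $N_j$ and that the following holds.
\begin{itemize}
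\item[(P3)] Bicharacteristic segments over $N_j$ that contain a unit covector have uniformly bounded duration, and $|\xi|$ is uniformly bounded from above and below on them.
\end{itemize}
This is possible by compactness. Indeed, each unit characteristic covector over $M_j$ flows out of $M_j$ in both time directions, and so do the nearby covectors. By (P3), bicharacteristics are injective curves, and we may pass to limits of segments lying over $K_j^\delta$.

A function $u\in C^\infty(X)$ is \emph{matched} if $u|_{M_1}$ and $u|_{M_2}$ have the same Taylor series on $\p M$. We write
\[
\sint f=\int_{M_1}f\,dV-\int_{M_2}f\,dV.
\]
If $u$ and $v$ are matched, the boundary terms in Green's formula cancel, so that
\begin{equation}\label{eq:green}
\sint v\,Pu=\sint u\,P^tv.
\end{equation}
We fix a cutoff $\chi$, supported in the collar and equal to $1$ near $\p M$. If $u$ is a function on $M_1$, we may regard $\chi u$ as a function on $M_2$. The notation $\negl$ refers to all $C^l$ norms. A set is \emph{residual} if its complement is meagre.

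\subsection*{Structure of the paper}
Section~\ref{sec:forward} derives integral identities from the boundary data. Section~\ref{sec:beams} constructs matched Gaussian beams, and Section~\ref{sec:foci} contains the geometric results. The main results are proved in five steps in Section~\ref{sec:proof}. Appendix~\ref{app} discusses the assumptions.

\section{The forward problem and integral identities}\label{sec:forward}
We begin with the linear theory of Duistermaat and H\"ormander.

\begin{proposition}[Linear equation, {\cite[Section 26.1]{Ho}}]\label{prop:linear}
Let $Q$ be $P_j$ or $P_j^t$, and let $K$ be $M_j$ or $K_j^\delta$ with $\delta$ small.
\begin{itemize}
\item[(i)] If $u$ is a distribution on $N_j$ supported in $K$ and $Qu\in H^t$, then $u\in H^{t+m-1}$ and $\norm{u}_{H^{t+m-1}}\leq C_t\norm{Qu}_{H^t}$.
\item[(ii)] $Q$ maps $C^\infty(M_j)$ onto itself, and it has a bounded right inverse on $H^t(M_j)$ for every $t\geq0$.
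\end{itemize}
\end{proposition}

In general these statements hold modulo the finite-dimensional spaces of smooth solutions of $Q$ and $Q^t$ supported in $K$. For $K=M_j$ these spaces are trivial by (A1). For $K=K_j^\delta$ they decrease with $\delta$ and have trivial intersection, so they are trivial for small $\delta$.

We record two consequences. First, if $f_\tau=\negl$ on $M_j$, then $QR_\tau=f_\tau$ has a solution $R_\tau=\negl$. Indeed, by the open mapping theorem there is for each $t$ a smooth solution with $\norm{R_\tau}_{H^t}\leq C_t\norm{f_\tau}_{H^{t'}}$, where $t'$ depends on $t$. We let $t\to\infty$ slowly with $\tau$. Second, applying (i) to $u|_{M_2}-\chi u|_{M_1}$ shows that a matched function satisfies
\begin{equation}\label{eq:matched_est}
\norm{u}_{H^t(M_2)}\leq C_t\big(\norm{u}_{H^{t+m}(M_1)}+\norm{Pu}_{H^t(M_2)}\big).
\end{equation}
The same estimate holds with $P^t$ in place of $P$.

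The next lemma is the form of higher order linearization that we use. Here and below, the roles of $M_1$ and $M_2$ can be exchanged.

\begin{lemma}[Transfer of formal solutions]\label{lem:transfer}
Let $U_\eps=\sum_{i=1}^l\eps^iu^{(i)}$, with $u^{(i)}\in C^\infty(M_1)$, satisfy $PU_\eps+a(x,U_\eps)=O(\eps^{l+1})$ on $M_1$. Then the functions $u^{(i)}$ extend to matched functions for which the same relation holds on $X$.
\end{lemma}
\begin{proof}
Let $G$ be a right inverse of $P_1$ on the algebra $H^{s+m}(M_1)$. By the implicit function theorem, the equation $R=-G(P_1U_\eps+a_1(x,U_\eps+R))$ has a solution $R=O(\eps^{l+1})$ that is analytic in $\eps$. Thus $u_\eps=U_\eps+R$ solves \eqref{eq:main} on $M_1$. By assumption there are solutions $\tilde u_\eps$ on $M_2$ with the same Cauchy data and with $\norm{\tilde u_\eps}_{H^s}\to0$ as $\eps\to0$.

The function $r_\eps=\tilde u_\eps-\chi u_\eps$ belongs to $H^m_0(M_2)$ and solves
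\begin{equation}\label{eq:r}
P_2r_\eps=\mathcal F(u_\eps)-\big[a_2(x,\chi u_\eps+r_\eps)-a_2(x,\chi u_\eps)\big],
\end{equation}
where
\[
\mathcal F(u)=\chi\big(P_1u+a_1(x,u)\big)-P_2(\chi u)-a_2(x,\chi u).
\]
Since the coefficients agree to infinite order on $\p M$, $\mathcal F$ is an analytic map from a neighbourhood of $0$ in $H^{s+m}(M_1)$ to $H^s_0(M_2)$. Equation \eqref{eq:r} remains true on $N_2$ after extension by zero. The bracket is $r_\eps$ times a function in $H^s(M_2)$, and multiplication by such a function preserves $H^t_0$ for integers $0\leq t\leq s$. Since $m\geq2$, repeated use of Proposition~\ref{prop:linear}(i) gives $r_\eps\in H^s_0(M_2)$.

By the same proposition, $P_2$ has a bounded left inverse on $H^s_0(M_2)$. Applying it to \eqref{eq:r} gives a fixed point equation for $r_\eps$. Its right-hand side is analytic in $(\eps,r)$ and has zero $r$-derivative at the origin. Since $r_\eps\to0$, the implicit function theorem shows that $r_\eps$ is analytic in $\eps$ near $0$.

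Let $r^{(i)}$ be its Taylor coefficients. Expanding \eqref{eq:r}, we see inductively for $i\leq l$ that $P_2r^{(i)}$ is smooth on $N_2$. Hence $r^{(i)}$ is smooth on $N_2$ and supported in $M_2$. The required extensions are $\chi u^{(i)}+r^{(i)}$.
\end{proof}

\begin{lemma}[Matched solutions]\label{lem:matched}
Every smooth solution of $Pu=0$, or of $P^tv=0$, on $M_1$ extends uniquely to a matched solution on $X$.
\end{lemma}
\begin{proof}
Uniqueness follows from (A1). Existence for $P$ is Lemma~\ref{lem:transfer} with $l=1$.

Let $P_1^tv=0$. The function $f=-P_2^t(\chi v)$ vanishes to infinite order on $\p M$. Every smooth solution of $P_2u=0$ extends to a matched solution, so \eqref{eq:green} gives $\int_{M_2}fu\,dV=0$. Therefore $P_2\phi\mapsto\int_{M_2}f\phi\,dV$ is a well-defined functional on $C^\infty(M_2)$. It is continuous by the open mapping theorem. It is thus a distribution $r$ supported in $M_2$ with $P_2^tr=f$. By Proposition~\ref{prop:linear}(i), $r$ is smooth on $N_2$, and $\chi v+r$ is the required extension.
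\end{proof}

Let $u,u_i$ be matched solutions of $Pu=0$ and let $v$ be a matched solution of $P^tv=0$. Suppose that $a=qz^k+O(z^{k+1})$, where $k\geq2$. We solve $Pw=qu^k$ on $M_1$ and apply Lemma~\ref{lem:transfer} to $\eps u-\eps^kw$. This extends $w$ to a matched function with $Pw=qu^k$ on $X$. By \eqref{eq:green} and polarization, we obtain the \textbf{first integral identity}
\begin{equation}\label{eq:id1}
\sint q\,v\,u_1\cdots u_k=0.
\end{equation}

In case (ii) of Theorem~\ref{thm:main} we need one more order. Let $w$ be matched with $Pw=qu^2$. We solve $Pw'=2quw$ on $M_1$ and apply Lemma~\ref{lem:transfer} to $\eps u-\eps^2w+\eps^3w'$. By (A1), the extensions of $u$ and $w$ are the given ones. Hence $\sint qvuw=0$. Polarization gives the \textbf{second integral identity}
\begin{equation}\label{eq:id2}
\sint q\,v\,(u_1w_{23}+u_2w_{13}+u_3w_{12})=0
\end{equation}
for all matched $w_{il}$ with $Pw_{il}=qu_iu_l$. Polarization and Lemma~\ref{lem:matched} also show that any smooth solution of this last equation on $M_1$ extends to a matched solution on $X$.

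\section{Gaussian beams}\label{sec:beams}
A maximal bicharacteristic in $M_j$ is \emph{regular} if it meets $\p M$ only at its two endpoints, and does so transversally. Let $C^\reg\subset C$ be the open set of covectors on regular bicharacteristics.

Consider the map $(t,\omega)\mapsto e^{tH_p}\omega$, where $\omega\in C$ lies over $\p M$. Its critical values are the covectors whose bicharacteristic in $N_j$ is somewhere tangent to $\p M$. By Sard's theorem, almost every bicharacteristic in $N_j$ is therefore transversal to $\p M$. In particular, $C^\reg$ is dense in $C$.

We recall the construction of Gaussian beams from \cite{Ra} and \cite[Section 3]{OSSU}. Let $\gamma(t)=(x(t),\xi(t))$ be a compact bicharacteristic segment over $N_j$. Since $V\neq0$, the curve $x(t)$ is immersed, and it is the axis of an immersed tube.

\begin{proposition}[Gaussian beams]\label{prop:beams}
On the tube there are a smooth phase $\varphi$ and an amplitude $\sigma_\tau\sim\sum_{i\geq0}\tau^{-i}\sigma_i$, supported near the axis, with the following properties.
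\begin{itemize}
\item[(i)] On the axis, $\varphi=0$, $d\varphi=\xi(t)$ and $\sigma_0\neq0$. The function $\operatorname{Im}\varphi$ is comparable to the squared distance from the axis.
\item[(ii)] The eikonal and transport equations hold to infinite order on the axis. The function $U=e^{i\tau\varphi}\sigma_\tau$, summed over the sheets of the tube, satisfies $PU=\negl$ away from the ends of the tube. Its semiclassical wave front set is $\gamma$.
\item[(iii)] The Taylor series of $\varphi$ and $\sigma_i$ on a hypersurface transversal to the axis may be prescribed at one point, subject to (i). They determine the Taylor series along the whole axis by ordinary differential equations.
\item[(iv)] The complex tangent plane of the graph of $d\varphi$ at $\gamma(t)$ is tangent to $\{p=0\}$, contains $H_p$, and is transported by the linearized Hamilton flow.
\end{itemize}
The same holds for $P^t$.
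\end{proposition}

We fix the initial values once and for all. If $\gamma$ enters $M_j$ transversally at $(x,\xi)$, we require that
\begin{equation}\label{eq:initial}
\varphi|_{\p M}=\xi\cdot z+i|\xi||z|^2,\qquad \sigma_\tau|_{\p M}=1
\end{equation}
to infinite order at $x$. Here $z$ denotes normal coordinates on $\p M$ centred at $x$. For $\omega\in C^\reg$, let $\sigma(\omega)$ be the value of $\sigma_0$ at $\omega$ for the beam through $\omega$. Let $\sigma'(\omega)$ be the corresponding value for $P^t$. These functions are continuous, nowhere zero and positively homogeneous of degree zero.

\begin{proposition}[Matched beams]\label{prop:matched}
Let $\gamma_1$ be a regular bicharacteristic in $M_1$ from $\omega_-$ to $\omega_+$. Then the maximal bicharacteristic $\gamma_2$ in $M_2$ that starts at $\omega_-$ ends at $\omega_+$. If $U_j$ is the beam along $\gamma_j$, there is a matched solution $u$ with $u=U_j+\negl$ on $M_j$. The leading amplitudes of $U_1$ and $U_2$ agree at $\omega_+$. The same holds for $P^t$.
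\end{proposition}
\begin{proof}
Prolong $\gamma_1$ by a short incoming arc and a short outgoing arc over $E$. We work over a collar $E'\subset E$ so thin that the ends of the tube lie outside it. By Section~\ref{sec:forward}, there is a solution $u=U_1+R$ on $M_1$ with $R=\negl$. Its matched extension is polynomially bounded in $\tau$ by \eqref{eq:matched_est}.

Extend $R$ smoothly to $E'$ with the same bounds, and continue $u|_{M_2}$ to $E'$ as $U_1+R$. The result $\tilde u$ is smooth on $M_2\cup E'$ and satisfies $P_2\tilde u=\negl$. Its semiclassical wave front set is invariant under the flow of $H_{p_2}$, see \cite[Theorem E.47]{DZ}. Over $E'$ it consists of the two arcs. Hence it contains $\gamma_2$ and a continuation of $\gamma_2$.

This continuation has points over $E'$ arbitrarily close to the endpoint of $\gamma_2$. The endpoint is therefore $\omega_-$ or $\omega_+$. Since bicharacteristics are injective, it is $\omega_+$.

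By \eqref{eq:initial}, the two beams have the same Taylor series along the incoming arc. Thus $\tilde u-U_2$ has no wave front set on that arc. By propagation it has none on the outgoing arc. It follows that $\tilde u-U_2=\negl$ locally in $E'$. We multiply by a cutoff that equals $1$ near $M_2$ and apply Proposition~\ref{prop:linear}(i) on $K_2^\delta$. This gives $\tilde u-U_2=\negl$ on $M_2$. In particular $U_1-U_2=\negl$ on $\p M$, which gives the claim about the amplitudes.
\end{proof}

The first assertion is a version of \cite[Theorem 1.1]{OSSU}. We also need it for bicharacteristics that touch the boundary.

\begin{corollary}\label{cor:scattering}
\begin{itemize}
\item[(i)] Let $\omega$ lie over $E\cup\p M$ and $\omega'$ over $E$. If they are joined by a bicharacteristic over $K_1^\delta$, then they are joined by one over $K_2^\delta$.
\item[(ii)] Two covectors over $\p M$ lie on the same bicharacteristic in $M_1$ if and only if they do so in $M_2$.
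\end{itemize}
\end{corollary}
\begin{proof}
(i) Approximate $\omega$ by covectors over $E$ whose bicharacteristics are transversal to $\p M$. Each approximating segment crosses $M_1$ in finitely many regular bicharacteristics. Replace these by the segments $\gamma_2$ of Proposition~\ref{prop:matched}, and pass to the limit using (P3).

(ii) Let $\omega$ lie over $\p M$, and let $\omega_+$ be the endpoint of its maximal bicharacteristic in $M_1$. Apply (i) to covectors $\omega'$ just beyond $\omega_+$, and let $\omega'\to\omega_+$ and $\delta\to0$. This shows that $\omega$ is joined to $\omega_+$ in $M_2$. The claim follows by transitivity and symmetry.
\end{proof}

Thus the maximal bicharacteristics in $M_1$ and $M_2$ come in pairs with the same covectors over $\p M$. We call the union of such a pair a \emph{ray}, and we write $\omega\sim\omega'$ if $\omega,\omega'\in C$ lie on the same ray. This equivalence relation is closed by (P3), and it commutes with multiplication by non-zero real numbers. If one half of a ray is regular, then so is the other.

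Let $B$ be the manifold of initial covectors of regular rays, and let
\[
\ell:C^\reg\to B
\]
map a covector to the initial covector of its ray. This is a submersion whose fibres are the regular rays. On $C$, the form $\alpha=\xi\cdot dx$ satisfies $\alpha(H_p)=mp=0$ and $i_{H_p}d\alpha=-dp=0$. Consequently
\begin{equation}\label{eq:alpha}
\alpha=\ell^*(\alpha|_B)\quad\text{on } C^\reg.
\end{equation}

\begin{lemma}\label{lem:u0}
There is a matched solution $u_0$ whose zero set is nowhere dense in $X$.
\end{lemma}
\begin{proof}
A regular ray passes over every non-empty open set. By Proposition~\ref{prop:matched}, the matched solutions that vanish on this set form a proper closed subspace of the Fr\'echet space of matched solutions. Apply Baire's theorem to the subspaces given by a countable base of open sets.
\end{proof}

\section{Separation of foci}\label{sec:foci}
Pairs of regular rays through a common point are parametrized by
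\[
Z=\{(x,\xi,\eta): x\in X,\ \xi,\eta\in C_x^\reg\}.
\]
We set $L(x,\xi,\eta)=(\ell(x,\xi),\ell(x,\eta))$. The fibre of $L$ through a point of $Z$ lists all the intersections of the two rays, in both manifolds.

Let $Z_0\subset Z$ be the set where $x\notin\p M$, $\xi\cdot V(\eta)\neq0$ and $\eta\cdot V(\xi)\neq0$. It is open, and it has full measure by (P1). On $Z_0$ the velocities $V(\xi)$ and $V(\eta)$ are linearly independent, since $\xi\cdot V(\xi)=0$. The kernel of $d\ell$ is spanned by $H_p$, so $L$ is an immersion on $Z_0$.

For a local diffeomorphism $\phi$ of $X$ we write $\phi_*(x,\xi)=(\phi(x),(d\phi)^{-t}\xi)$, and similarly for $(x,\xi,\eta)$.

\begin{proposition}[Generic intersections]\label{prop:generic}
There is a countable family $\G$ of diffeomorphisms between open subsets of the interior of $X$ such that a residual set of points $z=(x,\xi,\eta)\in Z_0$ has the following property. If $z'\in Z$ and $L(z')=L(z)$, then $z'\in Z_0$, and $z'=\phi_*z$ for some $\phi\in\G$ satisfying
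\begin{equation}\label{eq:focus}
\phi_*\omega\sim\omega\quad\text{for all } \omega\in C \text{ near } (x,\xi) \text{ or near } (x,\eta).
\end{equation}
\end{proposition}
\begin{proof}
Cover $Z_0$ by countably many open sets $O\Subset Z_0$ such that $L$ is an embedding near $\overline O$. Let $\rho_O$ be a smooth map, defined near $L(\overline O)$, with $\rho_O\circ L=\Id$ on $\overline O$.

The set $O\cap L^{-1}(L(Z\setminus Z_0))$ lies in the image of a null set under $\rho_O\circ L$. This is a smooth map between manifolds of equal dimension, so the set is null. It is also $\sigma$-compact, and hence meagre. We discard these sets. For each pair $O,O'$, the set $D=O\cap L^{-1}(L(\overline{O'}))$ is closed in $O$. We discard its boundary as well.

If $z$ has not been discarded and $L(z')=L(z)$, then $z'\in Z_0$. Moreover, for some $O,O'$, the point $z$ is interior to $D$ and $z'=\Theta(z)$, where $\Theta=\rho_{O'}\circ L$. On the interior of $D$ we have $L\circ\Theta=L$. Since $L$ is an immersion, $\Theta$ is a local diffeomorphism there.

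Write $\Theta(x,\xi,\eta)=(y,\xi',\eta')$. By \eqref{eq:alpha} we have the identities of one-forms
\begin{equation}\label{eq:forms}
\xi\cdot dx=\xi'\cdot dy,\qquad \eta\cdot dx=\eta'\cdot dy.
\end{equation}
Vary $\eta$ with $(x,\xi)$ fixed. Then $(y,\xi')$ stays on a fixed ray, so $\dot y$ is a multiple of $V(\xi')$. The second identity gives $\eta'\cdot\dot y=0$. Since $\eta'\cdot V(\xi')\neq0$, we get $\dot y=0$. In the same way, $y$ is locally independent of $\xi$.

Thus locally $y=\phi(x)$, and $\phi$ is a local diffeomorphism because $\Theta$ is. By \eqref{eq:forms}, $\Theta=\phi_*$ locally, and this implies \eqref{eq:focus}. Countably many neighbourhoods of this kind cover the interiors of the sets $D$. We let $\G$ consist of the corresponding maps $\phi$.
\end{proof}

We enlarge $\G$ by the identity, inverses and finite compositions. It remains countable. We call $z\in Z_0$ \emph{good} if it has the property in the proposition. This is not affected by multiplying $\xi$ or $\eta$ by a non-zero number.

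We fix a residual $\G$-invariant subset $X_0$ of the interior of $X$ such that, for every $x\in X_0$,
\begin{itemize}
\item $(x,\xi,\eta)$ is good for a residual set of $(\xi,\eta)\in C_x^2$;
\item two elements of $\G$ that agree at $x$ agree near $x$;
\item $u_0(x)\neq0$, where $u_0$ is given by Lemma~\ref{lem:u0}.
\end{itemize}
The first condition holds on a residual set by the Kuratowski--Ulam theorem \cite[Chapter 15]{Ox}. The second holds outside the boundaries of the countably many sets $\{\phi=\phi'\}$. To obtain invariance, we remove all $\G$-images of the exceptional points.

If $y$ is in the $\G$-orbit of $x\in X_0$, there is a unique germ $\phi_{xy}$ in $\G$ mapping $x$ to $y$. We write $(y,\xi_y)=(\phi_{xy})_*(x,\xi)$. For $\xi\in C_x^\reg$ we define the set of \emph{foci}
\[
F(x,\xi)=\{y : (\phi_{xy})_*\omega\sim\omega \text{ for all } \omega\in C \text{ near } (x,\xi)\}.
\]
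It contains $x$ and is unchanged when $\xi$ is multiplied by a non-zero number. The condition $y\in F(x,\xi)$ is open in $\xi$. If it holds, then $\xi\mapsto\xi_y$ maps a neighbourhood of $\xi$ in $C_x$ onto an open subset of $C_y$, and
\[
F(y,\xi_y)=F(x,\xi).
\]

Let $x\in X_0$ and let $(x,\xi,\eta)$ be good. Then the two rays meet exactly over the points of $F(x,\xi)\cap F(x,\eta)$. By the uniqueness of $\phi_{xy}$, each ray passes over such a point $y$ only once, with covector $\xi_y$ or $\eta_y$. The velocities there are independent. The intersections are therefore isolated, and by compactness there are finitely many of them.

\begin{lemma}[Phases at foci]\label{lem:phase}
Let $y\in F(x,\xi)$. Let $\varphi_x$ and $\varphi_y$ be the phases of the matched beam through $(x,\xi)$ near $(x,\xi)$ and $(y,\xi_y)$. Then $\varphi_y\circ\phi_{xy}-\varphi_x$ vanishes to third order at $x$.
\end{lemma}
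\begin{proof}
The values and the differentials agree. By Proposition~\ref{prop:beams}(iv) and \eqref{eq:initial}, the tangent plane of the graph of $d\varphi$ at any point of the ray is the preimage under $d\ell$ of one fixed complex subspace. Since $\ell\circ(\phi_{xy})_*=\ell$ near $(x,\xi)$, the differential of $(\phi_{xy})_*$ maps the plane at $(x,\xi)$ onto the plane at $(y,\xi_y)$. Hence the Hessians agree.
\end{proof}

\begin{lemma}[Separation]\label{lem:separation}
Let $R\subset X_0\cap M_j$ be non-empty. Then there are $x\in R$ and a non-empty open set $\mathcal U=-\mathcal U\subset C_x^\reg$ such that $F(x,\xi)\cap R=\{x\}$ for all $\xi\in\mathcal U$.
\end{lemma}
\begin{proof}
By (A3), there are $x\in R$ and a non-empty open subset of $C_x$ in which no covector refocuses at a point of $R$. We intersect it with the open dense set $C_x^\reg$ and add its negative. It remains to note that if $y\in F(x,\xi)\cap M_j$ and $y\neq x$, then $\xi$ refocuses at $y$.
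\end{proof}

\section{Proofs of the main results}\label{sec:proof}
In case (i) of Theorem~\ref{thm:main} we set $b=qu_0^{k-3}$. Then \eqref{eq:id1} gives
\begin{equation}\label{eq:id3}
\sint b\,v\,u_1u_2u_3=0
\end{equation}
for all matched solutions. In case (ii) we set $b=q^2$. In both cases $b\neq0$ on $X_0$.

\subsection{Step 1: A sum over foci}
Let $x\in X_0$. A triple $\theta=(\xi,\eta,\zeta)\in(C_x^\reg)^3$ is \emph{balanced} if $\xi\cdot V(\zeta)$ and $\eta\cdot V(\zeta)$ are non-zero and have opposite signs. We write
\[
\hat\xi=\frac{\xi}{|\xi\cdot V(\zeta)|},\qquad \hat\eta=\frac{\eta}{|\eta\cdot V(\zeta)|},\qquad F(x,\theta)=F(x,\xi)\cap F(x,\eta)\cap F(x,\zeta).
\]
If $y\in F(x,\theta)$, then $\theta_y=(\xi_y,\eta_y,\zeta_y)$ is also balanced, because $V(\zeta_y)$ is parallel to $d\phi_{xy}V(\zeta)$. We set
\[
S(x,\theta)=\pm b(x)\,\sigma(x,\xi)\,\sigma(x,\eta)\,\sigma(x,\zeta)\,\sigma'(x,-\zeta),
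\]
with the plus sign on $M_1$ and the minus sign on $M_2$.

Let $y$ be a focus of a covector at $x$. In case (i), we let $J_{xy}$ be the Jacobian of $\phi_{xy}$ at $x$ with respect to $dV$. In case (ii), (P2) gives a constant $c_{xy}\neq0$ with $p(y,\xi_y)=c_{xy}\,p(x,\xi)$ for all $\xi\in T_x^*X$. We then let $J_{xy}$ be the Jacobian divided by $c_{xy}$. In both cases $J_{xx}=1$ and $J_{xy'}=J_{xy}J_{yy'}$.

\begin{lemma}\label{lem:sum}
For every $x\in X_0$ and a residual set of balanced triples $\theta$,
\begin{equation}\label{eq:sum}
\sum_{y\in F(x,\theta)}J_{xy}\,S(y,\theta_y)=0.
\end{equation}
\end{lemma}
\begin{proof}
We take $\theta$ such that its three pairs are good and $p(x,\hat\xi+\hat\eta)\neq0$. The last condition is open, and we check that it is dense. Fix $\zeta$. Then $\hat\xi$ and $\hat\eta$ vary in hypersurfaces of two affine hyperplanes parallel to $V(\zeta)^\perp$. By (P1), these hypersurfaces have no flat open piece, so their tangent spaces differ for a dense set of pairs. At such a pair, $(\hat\xi,\hat\eta)\mapsto\hat\xi+\hat\eta$ is a submersion into $V(\zeta)^\perp$. The polynomial $p(x,\cdot)$ has no linear factor, so it does not vanish on an open subset of $V(\zeta)^\perp$. This proves density.

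Since $(\hat\xi+\hat\eta)\cdot V(\zeta)=0$, the implicit function theorem gives, for small $\eps>0$, a number $\eps'=\eps+O(\eps^2)$ such that
\[
\zeta^\eps=\zeta+\eps\hat\xi+\eps'\hat\eta\in C_x^\reg.
\]
Let $u_1,u_2,u_3$ be the matched beams through $\eps\hat\xi$, $\eps'\hat\eta$ and $\zeta$. Let $v$ be the matched beam for $P^t$ through $-\zeta^\eps$.

The first three rays meet exactly over the finite set $F(x,\theta)$. For small $\eps$ this set is contained in $F(x,\zeta^\eps)$. The projection of the fourth ray is $C^1$-close to that of the third, so it too passes over each of these points only once.

Let $\psi$ be the sum of the four phases near $x$. Then $\psi(x)=0$, $d\psi(x)=0$ and $\operatorname{Im}\psi''(x)>0$, the last because $V(\xi)$ and $V(\eta)$ are independent. Rescaling by $\tau^{-1/2}$ and using dominated convergence, we get
\[
\tau^{n/2}\int e^{i\tau\psi}h\,dV\to\kappa_\eps h(x)
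\]
for smooth $h$ supported near $x$. Here $\kappa_\eps$ is a positive multiple of $\det(-i\psi''(x))^{-1/2}$, so it is not zero. By Lemma~\ref{lem:phase}, the corresponding constant at $y\in F(x,\theta)$ is $\kappa_\eps$ times the Jacobian of $\phi_{xy}$.

In case (i), we multiply \eqref{eq:id3} by $\tau^{n/2}/\kappa_\eps$ and let $\tau\to\infty$. This gives
\begin{equation}\label{eq:sumeps}
\sum_{y\in F(x,\theta)}\pm J_{xy}\,b(y)\,\sigma(y,\xi_y)\,\sigma(y,\eta_y)\,\sigma(y,\zeta_y)\,\sigma'(y,-\zeta^\eps_y)=0.
\end{equation}

In case (ii), consider
\[
\Lambda_\eps=\frac1{p(x,\eps\hat\xi+\eps'\hat\eta)}+\frac1{p(x,\zeta+\eps\hat\xi)}+\frac1{p(x,\zeta+\eps'\hat\eta)}.
\]
The first denominator is $\eps^m(p(x,\hat\xi+\hat\eta)+O(\eps))$, and the other two are $\pm\eps+O(\eps^2)$. Since $m\geq2$, $\Lambda_\eps$ is finite and non-zero for small $\eps$. At any intersection point $y$ of two of the first three rays, the value of $p$ on the sum of their covectors is $c_{xy}$ times one of these denominators. In particular, it is not zero.

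Near $y$ we can therefore solve $PW_{il}=qu_iu_l+\negl$ by repeated division by $p$. If $\varphi_i$ and $\sigma_{0,i}$ are the phase and the leading amplitude of $u_i$, then
\[
W_{il}=\tau^{-m}e^{i\tau(\varphi_i+\varphi_l)}\Big(\frac{q\,\sigma_{0,i}\,\sigma_{0,l}}{p(\,\cdot\,,d\varphi_i+d\varphi_l)}+O(\tau^{-1})\Big).
\]
We cut off near each intersection point and add up the results. The errors are $\negl$, since $\operatorname{Im}(\varphi_i+\varphi_l)$ has a non-degenerate minimum at $y$. The function $W_{il}$ obtained is supported in the interior, so it is matched.

Correct $W_{il}$ on $M_1$ by a term $\negl$ to an exact solution, and let $w_{il}$ be its matched extension. By \eqref{eq:matched_est}, $w_{il}=W_{il}+\negl$ on $X$. We multiply \eqref{eq:id2} by $\tau^{m+n/2}/(\kappa_\eps\Lambda_\eps)$ and let $\tau\to\infty$. This again gives \eqref{eq:sumeps}.

In both cases, \eqref{eq:sum} follows as $\eps\to0$.
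\end{proof}

In case (i), the proof used only that $b$ is smooth and satisfies \eqref{eq:id3}. This already gives our second theorem.

\begin{proof}[Proof of Theorem~\ref{thm:a}]
Here $M_1=M_2=M$, and a matched solution consists of two copies of the same solution. Suppose that $a_1-a_2=f(x)z^l+O(z^{l+1})$ with $l\geq3$. It is enough to show that $f=0$.

Let $Pu=0$. By Proposition~\ref{prop:linear}(ii), the first equation has a formal solution to order $l$ with $u^{(1)}=u$. Transfer it to the second equation by Lemma~\ref{lem:transfer}. By (A1), the two formal solutions agree below order $l$. The difference $d$ of their coefficients of order $l$ vanishes to infinite order on $\p M$ and satisfies $Pd=-fu^l$. Hence $\int_Mfvu^l\,dV=0$ whenever $P^tv=0$. By polarization, \eqref{eq:id3} holds with $b=fu_0^{l-3}$ on $M_1$ and $b=0$ on $M_2$.

If $f\neq0$, apply Lemma~\ref{lem:separation} to $R=\{x\in X_0:b(x)\neq0\}$. For $\zeta\in\mathcal U$, the sum \eqref{eq:sum} then has exactly one non-zero term. This is a contradiction.
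\end{proof}

\subsection{Step 2: Pairing of generic points}
We return to Theorem~\ref{thm:main}. For $x,y\in X_0$ we write $x\approx y$ if the open set
\[
\mathcal W_{xy}=\{\xi\in C_x^\reg: y\in F(x,\xi)\}
\]
is dense in $C_x$. In that case the linear map $\xi\mapsto\xi_y$ takes $C_x$ into $C_y$, and onto $C_y$ by (P2). It follows that $\approx$ is an equivalence relation. Two distinct equivalent points of the same $M_j$ would form a self-focusing set. Thus each class contains at most one point of each manifold. Since orbits are countable, $F(x,\xi)$ is a union of classes for a residual set of $\xi\in C_x$.

We call distinct points $x\approx y$ \emph{twins} if
\begin{equation}\label{eq:twin}
S(x,\theta)+J_{xy}S(y,\theta_y)=0\quad\text{for all balanced } \theta\in\mathcal W_{xy}^3.
\end{equation}
This condition is symmetric in $x$ and $y$.

\begin{proposition}\label{prop:twins}
Every point of $X_0$ has a twin.
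\end{proposition}
\begin{proof}
Let $R$ be the set of points of $X_0$ without a twin. If $F(x,\theta)$ is a union of classes, the twins in it cancel in \eqref{eq:sum}. Hence, for $x\in X_0$ and a residual set of balanced triples,
\begin{equation}\label{eq:reduced}
\sum_{y\in F(x,\theta)\cap R}J_{xy}S(y,\theta_y)=0.
\end{equation}
No term is zero. A generic triple becomes balanced if we replace $\eta$ by $-\eta$ when necessary. Therefore
\begin{equation}\label{eq:notalone}
F(x,\theta)\cap R\neq\{x\}\quad\text{for a residual set of } \theta\in C_x^3.
\end{equation}

Suppose that $R$ is not empty, say $R\cap M_1\neq\emptyset$. Apply Lemma~\ref{lem:separation} to $R\cap M_1$ to obtain $x$ and $\mathcal U$. Set
\[
Y=R\cap M_2\cap\bigcup_{\xi\in\mathcal U}F(x,\xi).
\]
This set is not empty, by \eqref{eq:notalone}.

We claim that every point of $Y$ is equivalent to $x$. Otherwise, apply Lemma~\ref{lem:separation} to $Y'=\{y\in Y:y\not\approx x\}$ to obtain $y\in Y'$ and $\mathcal U'\subset C_y$. Let $\mathcal U''\subset C_y$ be the image of the non-empty open set $\mathcal U\cap\mathcal W_{xy}$. For $\xi\in\mathcal U''$ and $\zeta\in\mathcal U'$ we have
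\[
F(y,\xi)\cap R\subset\{x\}\cup Y,\qquad F(y,\zeta)\cap Y'=\{y\}.
\]
So every point of $F(y,\xi)\cap F(y,\zeta)\cap R$ other than $y$ is equivalent to $x$. By \eqref{eq:notalone} at the point $y$, there is a dense set of $\eta\in C_y$ for which $F(y,\eta)$ is a union of classes and meets the class of $x$. For these $\eta$ we have $x\in F(y,\eta)$. Thus $y\approx x$, which is a contradiction.

It follows that $Y=\{y\}$, where $y\approx x$. On $\mathcal W_{xy}^3$, consider the continuous function
\[
h(\xi,\eta,\zeta)=-J_{xy}\,S(y,\theta_y)/S(x,\theta).
\]
It is a product of functions of $\xi$, $\eta$ and $\zeta$ separately. By \eqref{eq:reduced} and continuity, $h=1$ on the balanced triples with $\xi\in\mathcal U$ or $\eta\in\mathcal U$.

Let $(\xi,\eta,\zeta)\in\mathcal W_{xy}^3$ be any balanced triple. By (P1), and since $\mathcal U=-\mathcal U$, there is $e\in\mathcal U\cap\mathcal W_{xy}$ such that $e\cdot V(\zeta)$ has the sign of $\xi\cdot V(\zeta)$. The product structure gives
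\[
h(\xi,\eta,\zeta)=\frac{h(e,\eta,\zeta)\,h(\xi,-e,\zeta)}{h(e,-e,\zeta)}=1.
\]
Thus $x$ and $y$ are twins, which contradicts $x\in R$.
\end{proof}

\subsection{Step 3: The diffeomorphism and the principal symbol}
Let $\Gamma$ be the set of triples $(x,y,A)$, where $x\in M_1$, $y\in M_2$, and $A:T_x^*M_1\to T_y^*M_2$ is a linear isomorphism such that
\[
AC_x=C_y,\qquad (x,\xi)\sim(y,A\xi)\quad\text{for all }\xi\in C_x.
\]
Since $\sim$ is closed, each pair of twins gives an element of $\Gamma$. Also $(x,x,\Id)\in\Gamma$ for $x\in\p M$.

By (P1), there are continuous local frames of characteristic covectors. Together with (P3), this shows that $A$ and $A^{-1}$ are bounded on $\Gamma$. As $\sim$ is closed and $C$ is a fibre bundle, $\Gamma$ is compact. Its projections to $M_1$ and $M_2$ have dense images by Proposition~\ref{prop:twins}, so they are onto.

They are also injective. Suppose that $(x,y,A)$ and $(x,y',A')$ are distinct elements of $\Gamma$. By (P1), for an open dense set of $\xi\in C_x$, the covectors $(y,A\xi)$ and $(y',A'\xi)$ are distinct points of one bicharacteristic in $M_2$. Then $\{y,y'\}$ is self-focusing, contrary to (A3). The other projection is treated in the same way.

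Thus $\Gamma$ is the graph of a continuous map $x\mapsto(\Phi(x),A_x)$, and $\Phi:M_1\to M_2$ is a homeomorphism. We extend $\Phi$ and $\Psi(x,\xi)=(\Phi(x),A_x\xi)$ continuously to $N_1$ by the identity over $E$.

We next show that $\Phi$ is smooth on $N_1$. Let $\omega_0\in C$ lie over $x_0\in M_1$. Choose $T>0$ such that $e^{TH_{p_1}}\omega_0$ lies over $E$. Let $\omega$ be a characteristic covector near $\omega_0$. Then $\Psi(\omega)$ and $e^{TH_{p_1}}\omega$ are joined by a bicharacteristic over a fixed $K_2^\delta$. If $\omega$ lies over $E$, this is Corollary~\ref{cor:scattering}(i). Otherwise we apply that corollary to the endpoint of the maximal bicharacteristic of $\omega$ in $M_1$, which is joined to $\Psi(\omega)$ in $M_2$. Hence
\[
\Psi(\omega)=e^{t(\omega)H_{p_2}}e^{TH_{p_1}}\omega.
\]
The time $t(\omega)$ is unique and bounded by (P3), and therefore continuous.

By (P1), there are two covectors in $C_{x_0}$ whose images under $A_{x_0}$ have independent velocities. Extend them to smooth local sections of the characteristic set. Inserting these sections in the last formula and projecting to $N_2$, we get
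\[
\Phi(x)=c_1(x,t_1(x))=c_2(x,t_2(x)).
\]
Here the maps $c_i$ are smooth, the functions $t_i$ are continuous, and $\p_tc_1$ and $\p_tc_2$ are independent at the points corresponding to $x_0$. Apply the implicit function theorem to two suitable components of $c_1(x,t_1)=c_2(x,t_2)$. It shows that $t_1$ and $t_2$ are smooth near $x_0$. So $\Phi$ is smooth, and by symmetry it is a diffeomorphism.

The set $X_0\cap M_1$ is covered by the countably many locally closed sets
\[
\{x:\Phi(x)=\phi(x),\ A_x=(d\phi(x))^{-t}\},\qquad\phi\in\G.
\]
By Baire's theorem, the union of their interiors is dense. Hence $A_x=(d\Phi(x))^{-t}$ everywhere. By (P2), $p_2\circ\Phi_*=c\,p_1$ for a smooth nowhere vanishing real function $c$ on $N_1$, which equals $1$ on $E$.

We pull back the second equation by $\Phi$ and divide it by $c$. This preserves all our assumptions. From now on,
\[
M_1=M_2=M,\qquad p_1=p_2=p,
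\]
and we use the same auxiliary metric on both copies. The two halves of a ray are now copies of each other, and the two halves of a matched beam have the same phase.

\subsection{Step 4: Terms of order $m-1$}
Let $f$ be the symbol of order $m-1$ of $P_2-P_1$. It vanishes over $E$. For regular $\omega$, let $r(\omega)$ be the value of $\sigma$ on $M_2$ divided by its value on $M_1$. Define $r'$ in the same way from $\sigma'$. The first transport equations and Proposition~\ref{prop:matched} give
\begin{equation}\label{eq:transport}
H_pr=-ifr,\qquad r=1\text{ at both ends of every regular bicharacteristic}.
\end{equation}
Under $\xi\mapsto-\xi$, both $H_p$ and $f$ are multiplied by $(-1)^{m-1}$. So $r(x,-\xi)$ also solves \eqref{eq:transport}, and $r$ is even in $\xi$.

We apply Step 2 to the transformed equations. Since $(x,x,\Id)\in\Gamma$, the twin of $x\in X_0\cap M_1$ is its copy $y\in M_2$, and $d\phi_{xy}(x)=\Id$. Thus \eqref{eq:twin} reads
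\begin{equation}\label{eq:b}
b|_{M_1}(x)=b|_{M_2}(x)\,r(x,\xi)\,r(x,\eta)\,r(x,\zeta)\,r'(x,-\zeta)
\end{equation}
for all balanced triples. Fixing $\eta$ and $\zeta$, we see that $r(x,\cdot)$ is constant on one of the two sets $\pm\xi\cdot V(\zeta)>0$. Since $r$ is even and continuous, it is constant on $C_x^\reg$.

The function $r$ extends smoothly to the whole characteristic set over $M\cup E$, with the value $1$ over $E$. To see this, take $\omega_0\in C$ and $T>0$ such that $e^{-TH_p}\omega_0$ lies over $E$. By \eqref{eq:transport},
\[
r(\omega)=\exp\Big(-i\int_{-T}^0f(e^{tH_p}\omega)\,dt\Big)
\]
for the dense set of $\omega$ near $\omega_0$ whose bicharacteristics are transversal to $\p M$. The right-hand side is smooth in $\omega$.

The extension is constant on a dense set of fibres, and hence on all of them. So $r=\beta(x)$, where $\beta$ is smooth, nowhere zero and equal to $1$ on $E$. We replace $P_2$ by $\beta^{-1}P_2\beta$, and $a_2(x,z)$ by $\beta^{-1}a_2(x,\beta z)$. The symbol of order $m-1$ of $P_2-P_1$ becomes $f-i\beta^{-1}H_p\beta$. This vanishes on $C$ by \eqref{eq:transport}, so it vanishes identically by (P2).

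Now $P_2-P_1$ has order at most $m-2$, and $r=r'=1$. Applying \eqref{eq:b} to the new equations, we get $b|_{M_1}=b|_{M_2}$. In case (ii) this gives $q_1=q_2$, because $M$ is connected and these nowhere vanishing functions agree on $\p M$.

\subsection{Step 5: Lower order terms}
Suppose that $P_2-P_1$ has order at most $m-1-d$, where $1\leq d\leq m-1$. Let $f$ be its symbol of that order. We show that $f=0$.

The amplitudes $\sigma_0,\dots,\sigma_{d-1}$ of a matched beam can be taken equal on the two copies of $M$. By the next transport equation, the difference of the amplitudes $\sigma_d$ on the axis is $\lambda\sigma_0$, where
\[
H_p\lambda=-if,\qquad \lambda=0\text{ at the initial covector}.
\]
The function $\lambda$ is continuous on $C^\reg$ and positively homogeneous of degree $-d$. Let $\lambda'$ be the corresponding function for the transposes.

We use the beams from the proof of Lemma~\ref{lem:sum}, with $x\in X_0\cap M_1$. The integrands over $M_1$ and $M_2$ now have the same phase, and their amplitudes first differ at relative order $\tau^{-d}$. At a point $y\in F(x,\theta)\cap M_1$, the relative difference is
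\[
\tau^{-d}\big[\lambda(y,\eps\hat\xi_y)+\lambda(y,\eps'\hat\eta_y)+\lambda(y,\zeta_y)+\lambda'(y,-\zeta_y^\eps)\big]+O(\tau^{-d-1}).
\]
Here $\hat\xi_y$ and $\hat\eta_y$ are the images of $\hat\xi$ and $\hat\eta$. This formula also holds in case (ii), since $P_2-P_1$ enters the construction of $W_{il}$ from $u_iu_l$ only at relative order $\tau^{-d-1}$.

We take the limit $\tau\to\infty$ as before, with an additional factor $\tau^d$. We then multiply by $\eps^d$ and let $\eps\to0$. For a residual set of balanced triples, this gives
\begin{equation}\label{eq:lower}
\sum_{y\in F(x,\theta)\cap M_1}J_{xy}\,S(y,\theta_y)\big[\lambda(y,\hat\xi_y)+\lambda(y,\hat\eta_y)\big]=0.
\end{equation}

Let $R$ be the set of $x\in X_0\cap M_1$ for which $\lambda(x,\cdot)$ is not identically zero. Suppose that $R\neq\emptyset$, and take $x$ and $\mathcal U$ from Lemma~\ref{lem:separation}. For $\zeta\in\mathcal U$, only $y=x$ contributes to \eqref{eq:lower}. By continuity,
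\begin{equation}\label{eq:last}
\lambda(x,\xi)\,|\xi\cdot V(\zeta)|^d+\lambda(x,\eta)\,|\eta\cdot V(\zeta)|^d=0
\end{equation}
for all balanced triples with $\zeta\in\mathcal U$.

Fix such a triple $(\xi_0,\eta,\zeta)$ with $\lambda(x,\eta)\neq0$. By (P1), there is $\zeta'\in\mathcal U$ close to $\zeta$ such that $V(\zeta')$ is not parallel to $V(\zeta)$. Comparing \eqref{eq:last} for $\zeta$ and $\zeta'$, we get
\[
\xi\cdot\Big(\frac{V(\zeta)}{\eta\cdot V(\zeta)}-\frac{V(\zeta')}{\eta\cdot V(\zeta')}\Big)=0
\]
for all $\xi\in C_x$ near $\xi_0$. This contradicts (P1).

Hence $R$ is empty, and $\lambda=0$ by continuity. It follows that $f$ vanishes on $C$, so $f=0$ by (P2). Induction on $d$ gives $P_1=P_2$. In both cases $a_1-a_2=O(z^3)$, so Theorem~\ref{thm:a} gives $a_1=a_2$.

Undoing the transformations of Steps 3 and 4, we obtain \eqref{eq:gauge} with $\mu=(c\beta)^{-1}$. The maps $\Phi$, $\mu$ and $\beta$ are smooth on $N_1$ and trivial on $E$, so they are trivial to infinite order on $\p M$. Theorem~\ref{thm:main} is proved. \qed

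\begin{proof}[Proof of Corollary~\ref{cor:metric}]
A quadratic form of rank at least three is irreducible, so Theorem~\ref{thm:main} applies. The non-linear terms in \eqref{eq:gauge} give $\mu\beta^k=1$. The second order terms give $\Phi^*g_2=\varrho g_1$, where $\varrho=\mu\beta=\beta^{1-k}$. This function is real, and it is positive since it equals $1$ on $\p M$. The first order terms give $d(\varrho^{(n-2)/2}\beta^2)=0$, so $\varrho^{(n-2)/2}\beta^2=1$. Thus $\beta>0$ and $\beta^{4-(k-1)(n-2)}=1$. The exponent is non-zero by assumption, and therefore $\beta=\varrho=1$.
\end{proof}

\appendix
\section{On the admissibility conditions}\label{app}
A strictly hyperbolic symbol of even order satisfies (A2). Its real zeros are simple, and its factors are hyperbolic, so they have real zeros. If it had a linear factor, the complementary factor would have odd degree. Since $n\geq3$, the two would have a common non-zero real root, which is impossible.

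\begin{proposition}
Condition (A3) holds in each of the following cases.
\begin{itemize}
\item[(i)] $M\subset\R^n$, and $p$ has constant coefficients and satisfies (A2).
\item[(ii)] $p$ is the symbol of $\square_g$, no null geodesic is trapped, and every $x\in M$ lies on a maximal null geodesic of $M$ along which no point is conjugate to $x$.
\item[(iii)] $p$ is the symbol of $\square_g$, and $M$ is a compact domain in a connected globally hyperbolic spacetime with a non-compact Cauchy surface. In this case $P$ is admissible, whatever its lower order terms are.
\end{itemize}
\end{proposition}
\begin{proof}
(i) The projected bicharacteristics are straight lines. Refocusing would make the direction of $V$ constant on an open set, contrary to (P1).

For (ii) and (iii), suppose that $\xi\in C_x$ refocuses at $y$. The regular points of $\exp_x$ that are mapped to $y$ are isolated, and hence countable. So $\xi$ is a limit of directions along which $y$ is conjugate to $x$. By compactness, the set of null directions at $x$ that have a conjugate point in $M$ is closed. At a point of a self-focusing set, every null direction therefore has a conjugate point. This proves (ii).

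(iii) Condition (A1) follows from global hyperbolicity and uniqueness in the Cauchy problem. Let $t$ be a time function. There is $\delta>0$ such that $t$ changes by at least $\delta$ between conjugate points on null geodesics in $M$. Suppose that $R$ is self-focusing, and choose $x\in R$ with $t(x)<\inf_Rt+\delta$. The points of $R$ that are conjugate to $x$ along null geodesics then lie in its future. As above, every future-directed null geodesic from $x$ has a conjugate point in $M$. Penrose's argument \cite[proof of Theorem 14.61]{ON} shows that $\p I^+(x)$ is compact, and then that the Cauchy surface is compact. This is a contradiction.
\end{proof}

Part (iii) is close to the non-refocusing theorem in \cite{CR,Low}. It applies to compact domains in $\R\times M_0$, where $M_0$ is any compact connected Riemannian manifold with non-empty boundary. Indeed, $M_0$ embeds in a complete non-compact manifold.

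\begin{example}\label{ex}
Let $M=[0,2\pi+1]\times S^3$ and $P=\p_t^2-\Delta_{S^3}+1$. Conditions (A1) and (A2) hold, but $M$ is self-focusing. The eigenvalues of $1-\Delta_{S^3}$ are squares of positive integers, so every solution of $Pu=0$ is $2\pi$-periodic in $t$. Take a non-zero $\psi\in C_c^\infty((0,1))$ and set
\[
a_1=\psi(t)z^3,\qquad a_2=\psi(t-2\pi)z^3.
\]
For both equations, the evolution from $t=0$ to $t=2\pi+1$ is the same non-linear evolution of duration one, composed with the identity. The two equations thus have the same boundary data, although $a_1\neq a_2$.
\end{example}

\end{document}
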